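# Acylindrical hyperbolicity under the C(6) condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gruber and Sisto proved that a group defined by a Gr(7)-labelled graph with finite components is virtually cyclic or acylindrically hyperbolic. We prove that a group defined by a Gr(6)-labelled graph with finite components is finitely presented or acylindrically hyperbolic. We also prove that every classical C(6) group, finitely presented or not, is cyclic, infinite dihedral or acylindrically hyperbolic. The constant 6 is optimal. The finitely presented alternative in the graphical theorem is necessary: we give a Gr(6)-labelled graph on 21 vertices whose group acts geometrically on an Ã₂-building.

## 1. Introduction

### Previous results

Gruber and Sisto [GS, Theorems 1.1 and 1.3] proved that groups defined by Gr(7)-labelled graphs with finite components, and in particular classical C(7) groups, are virtually cyclic or acylindrically hyperbolic. Later work treats cubical presentations [AH] and the acylindricity of the Gruber–Sisto action [CG], in both cases under stronger, metric conditions.

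The proof in [GS] rests on the hyperbolicity of the Cayley graph with its relators coned off. Under C(6) this space can contain flats, and the known results are weaker.

- Gruber [G1] found non-abelian free subgroups in infinitely presented Gr(6) groups.
- Gruber [G2] proved SQ-universality for infinitely presented classical C(6) groups, for finitely presented ones with sufficiently many non-redundant relators, and for certain graphical quotients of free products of infinite groups. For general finite C(6) presentations he refers to a claim in Al-Janabi's thesis and to unpublished work of Al-Janabi, Collins, Edjvet and Spanu.
- C(6) groups act on systolic complexes [Wi, OP]. Recent applications concern Property A [BCGO] and torsion subgroups [DG].

To my knowledge, acylindrical hyperbolicity was not known for either classical or graphical C(6) groups.

### New results

**Theorem A.** Let Γ be a Gr(6)-labelled graph over an alphabet S. Suppose that one of the following holds.

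1. All components of Γ are finite, and G(Γ) is not finitely presented.
2. S is finite, and Γ has infinitely many pairwise non-isomorphic finite components that are not trees. The other components are arbitrary.

Then G(Γ) is acylindrically hyperbolic and has no non-trivial finite normal subgroup.

**Theorem B.** Every group with a classical C(6) presentation is cyclic, infinite dihedral or acylindrically hyperbolic. There is no restriction on the number of generators or relators.

**Theorem C.** There is a connected Gr(6)-labelled graph with 21 vertices, over two letters, whose group is neither virtually cyclic nor acylindrically hyperbolic.

Every group has a C(5) presentation (see [G2, §1]), so 6 cannot be lowered. By [DGO], the countable groups in Theorem A are SQ-universal and have simple reduced C\*-algebras. Theorem B similarly implies Al-Janabi's claim. We do not treat the free product versions of the results of [GS], or graphs all of whose components are infinite.

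### Method

We find a strongly contracting WPD element for the action on the nerve of the relators, which need not be hyperbolic. This nerve is due to Wise [Wi], and to Osajda and Prytuła [OP] in the graphical case. The piece distance, and the idea of multiplying "halves of relators" that meet without cancellation, come from [G1, G2].

A chain of half-relators gives a geodesic in the nerve, but it may bound a flat. Section 3 shows that one extra unit of angle per period makes it contracting. Sections 4 and 5 construct periodic chains with that extra unit.

## 2. Pieces

Let Γ be a graph whose edges are oriented and labelled by S. Write S^± = S ⊔ S⁻¹, and let out(v) ⊂ S^± be the set of letters read on edges leaving a vertex v. The labelling is *reduced* if distinct oriented edges leaving a vertex read distinct letters. All maps of labelled graphs preserve labels. Two vertices are *equivalent* if an automorphism of Γ takes one to the other.

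A path is a *piece* if its label can be read from two inequivalent vertices. We also count trivial paths as pieces. The graph is *Gr(6)-labelled* if the labelling is reduced and every closed path that is a concatenation of at most five pieces is null-homotopic. Put

G = G(Γ) = ⟨ S | labels of closed paths in Γ ⟩.

A classical C(6) presentation gives such a graph, with one cycle for each relator.

From now on Γ is Gr(6)-labelled. Discarding repetitions, we assume that its components are pairwise non-isomorphic. Subpaths, inverses and reductions of pieces are pieces.

Let δ(x,y) be the least number of pieces whose concatenation joins x to y, or ∞ if there is no such path. For sets of vertices, take the minimum. For inequivalent vertices x and x′, let

T(x|x′) = { endpoints of paths starting at x whose labels can also be read from x′ }.

This set contains x, and any two of its vertices are joined by a piece.

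For a set C of vertices, let N_k(C) be the union of all paths that start in C and are concatenations of at most k pieces. Write N(C) = N₂(C). A finite component is *narrow* if its vertices, together with those edges that are pieces, form a tree. Otherwise it is *wide*.

**Lemma 1.**

(a) If C is non-empty and any two vertices of C are joined by a piece, then N(C) is a tree and N₁(C) is a subtree.

(b) For a vertex x, every reduced piece with both endpoints in N(x) lies in N(x).

(c) If x lies in a wide component, that component contains a vertex y with δ(x,y) ≥ 3.

*Proof.* (a) Both graphs are connected. Lift one vertex c₀ ∈ C to the universal cover of its component, and lift each c ∈ C along a piece from c₀. Closed paths made of three pieces are null-homotopic, so any two of these lifts are joined by the lift of a piece. The lifts of the paths defining N(C) therefore form a subtree mapping onto N(C). Two distinct vertices of this subtree with the same image would give an essential closed path made of at most 2+1+2 pieces. So the subtree maps isomorphically onto N(C).

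(b) Join both endpoints to x inside N(x), each by at most two pieces. The resulting closed path has at most five pieces, so it is null-homotopic. Hence the given piece is the reduction of a path in N(x).

(c) Otherwise N(x) is a spanning tree whose edges are pieces. By (b) it contains every edge of the component that is a piece, so the component is narrow. ∎

**Lemma 2.** Delete all narrow components from Γ, and delete from S the labels of those of their edges that are not pieces. The result is a Gr(6)-labelled graph defining the same group.

*Proof.* An automorphism of a narrow component preserves a finite tree and the edge orientations. It therefore fixes a vertex, so it is trivial. Consequently the label of an edge outside this tree occurs nowhere else in Γ.

The relations from this component say exactly that each such letter equals a certain word read in the tree. The letters of these words are pieces and are not deleted. So the deletions form a Tietze transformation. They create no new pieces. ∎

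## 3. A criterion for acylindrical hyperbolicity

**Definition.** A *circuit* is a sequence (Γᵢ, xᵢ, yᵢ), indexed by i ∈ ℤ/m with m ≥ 1, in which Γᵢ is a finite component containing the vertices xᵢ and yᵢ, and:

- yᵢ and xᵢ₊₁ are inequivalent for every i;
- the *gaps* δ( T(xᵢ|yᵢ₋₁), T(yᵢ|xᵢ₊₁) ) are all at least 2, and one of them is at least 3.

**Proposition 3.** Suppose that Γ has a circuit. Then G has no non-trivial finite normal subgroup. Moreover, either G is acylindrically hyperbolic, or G is isomorphic to ℤ or D_∞ and every component in the circuit has exactly two vertices.

We use the following result.

**Contraction criterion** ([BBF, Theorems H and I], [Os]). Let G act isometrically on a geodesic space, and let g ∈ G have quasi-isometrically embedded orbits. Suppose that:

- for some ⟨g⟩-orbit O, the nearest point projections to O of balls disjoint from O have uniformly bounded diameter;
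- (WPD) for every point x and every K there is k > 0 such that only finitely many elements of G move both x and gᵏx by at most K.

Then G is virtually cyclic or acylindrically hyperbolic.

### 3.1 The nerve

For each letter not occurring in Γ, add a component consisting of a single edge with that label and distinct endpoints. This does not affect G, the Gr(6) condition or the circuit.

Let X be the Cayley graph of G, with one oriented edge for each element of G × S. The action of G on X is free. A *cell* is the image in X of a component of Γ under a map of labelled graphs. Every edge of X lies in a cell. A path lying in two distinct cells is a piece, since maps that agree at one vertex agree on its whole component.

We quote three facts.

- **(F1)** Every map from a component of Γ to X is injective [G1, Lemma 4.1].
- **(F2)** The intersection of two cells is empty or connected [GS, Lemma 2.17]. So a non-empty intersection of distinct cells is a tree.
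- **(F3)** Every closed path in X bounds a van Kampen diagram in which the boundary of each face maps to an embedded cycle in a cell, and faces sharing an edge have distinct cells [GS, Lemma 2.4].

By (F1), δ makes sense in each cell. Let W be the flag simplicial complex whose vertices are the cells, two distinct cells being adjacent if they intersect. The next two lemmas are essentially in [Wi, OP]. We include proofs in the generality we need.

**Lemma 4.** Three pairwise intersecting cells have a common vertex.

*Proof.* Suppose A₁, A₂, A₃ have none. Choose vertices vᵢ ∈ Aᵢ₋₁ ∩ Aᵢ, paths pᵢ in Aᵢ from vᵢ to vᵢ₊₁, and a diagram D for p₁p₂p₃ as in (F3). Make these choices so that D has as few edges as possible. The three corners vᵢ are distinct.

The diagram has no vertex of degree one. Otherwise we could delete the edge at that vertex, moving the corner along the edge if the vertex is a corner.

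If a face shares an edge with pᵢ, its cell is not Aᵢ. Otherwise we could delete the face and the edge, and reroute pᵢ around the face.

Suppress all vertices of degree two other than the corners. Every side of a face now lies in two distinct cells, so it is a piece. Thus every face has at least six sides. The numbers of vertices, edges and faces satisfy 2E ≥ 3V − 3 and 2E ≥ 6F + 1. Hence

6 = 6V − 6E + 6F ≤ (4E + 6) − 6E + (2E − 1) = 5,

a contradiction. ∎

**Lemma 5.** W is systolic: it is connected and simply connected, and its vertex links have no induced cycles of length 4 or 5.

*Proof.* W is connected because X is connected and covered by cells.

The cells containing a given vertex or edge c of X span a simplex Δ_c, possibly of infinite dimension. Define φ: X → W by sending each vertex v to a vertex of Δ_v, sending the midpoint of each edge e to a vertex of Δ_e, and extending linearly. Then φ maps each cell into its closed star, which is contractible. Loops in cells normally generate π₁X, so φ is trivial on π₁.

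Given an edge loop A₁, …, A_k in W, choose vᵢ ∈ Aᵢ₋₁ ∩ Aᵢ and paths pᵢ in Aᵢ from vᵢ to vᵢ₊₁. The vertices φ(vᵢ), Aᵢ₋₁, Aᵢ span a simplex, and φ(pᵢ) lies in the star of Aᵢ. So the loop is homotopic to φ(p₁⋯p_k), and is null-homotopic.

Now suppose A₁, …, A_k is an induced cycle in the link of R, with k ∈ {4,5}. By Lemma 4 and (F2) we can choose pᵢ inside R ∩ Aᵢ. The pᵢ are pieces, so p₁⋯p_k lifts to a closed path in the universal covering tree of R. The lifts of p₁ and p₃ are disjoint. The segment joining them is traversed both by the lift of p₂ and by the lift of p₄⋯p_k. So A₂ meets some A_j with j ≥ 4, a contradiction. ∎

We use the standard filling property of systolic complexes [JS, Lemmas 1.6 and 1.7]; see also [Ch]. Every embedded cycle in W bounds a triangulated disc, mapped simplicially to W and injectively on each triangle, in which every interior vertex lies in at least six triangles. If t(v) denotes the number of triangles at v, the Gauss–Bonnet formula gives

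$$\sum_{v\text{ on the boundary}} (3-t(v))\ \ge\ 6. \tag{1}$$

Distances d and geodesics below are taken in the 1-skeleton of W.

### 3.2 The axis

Extend the circuit periodically to i ∈ ℤ. Choose maps fᵢ: Γᵢ → X with fᵢ(yᵢ) = fᵢ₊₁(xᵢ₊₁), and put Rᵢ = fᵢ(Γᵢ). Consecutive cells are distinct because yᵢ and xᵢ₊₁ are inequivalent. So γ = (Rᵢ) is an edge path in W. There is g ∈ G with gfᵢ = fᵢ₊ₘ for all i.

By (F2), the vertex sets of Rᵢ ∩ Rᵢ₋₁ and Rᵢ ∩ Rᵢ₊₁ are the images under fᵢ of T(xᵢ|yᵢ₋₁) and T(yᵢ|xᵢ₊₁).

The *angle* at Rᵢ is the distance from Rᵢ₋₁ to Rᵢ₊₁ in the link of Rᵢ. Let A₀, …, A_k be a path between them in this link. Lemma 4 gives vertices v_j ∈ Rᵢ ∩ A_{j−1} ∩ A_j for 1 ≤ j ≤ k. Consecutive ones are joined by pieces in Rᵢ, so the i-th gap is at most k − 1.

Thus all angles are at least 3. Call Rᵢ *sharp* if its angle is at least 4. Any m consecutive vertices of γ include a sharp one.

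**Lemma 6.** Suppose an embedded cycle in W consists of a non-trivial subpath σ of γ and k ≥ 0 non-trivial geodesics. Then the number n of sharp interior vertices of σ satisfies n ≤ 3k − 4.

*Proof.* Fill the cycle and apply (1). Each of the k+1 corners contributes at most 2. At an interior vertex of σ, the number t(v) is at least the angle. So these vertices contribute at most −n in total.

At an interior vertex of a geodesic side, t(v) ≥ 2. Between two such vertices with t = 2 there is one with t ≥ 4. Indeed, suppose that consecutive interior vertices v₀, …, v_j have t-values 2, 3, …, 3, 2. The apexes of the triangles on the j edges between them give a path of length j+1 from v₋₁ to v_{j+1}, which is impossible on a geodesic. So the interior of each geodesic side contributes at most 1.

Altogether, 6 ≤ 2(k+1) + k − n. ∎

In particular the cases k = 0 and k = 1 cannot occur. Since γ does not backtrack, the first case shows that γ is embedded. The second shows that every geodesic with endpoints on γ lies in γ. So **γ is a convex geodesic line**, and g translates it by m.

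Call a set of 9m consecutive vertices of γ a *window*.

**Lemma 7.** A concatenation of at most four geodesic edge paths from Rᵢ to R_j meets every window lying strictly between Rᵢ and R_j.

*Proof.* Suppose it avoids such a window I. Among all concatenations of at most four geodesics that avoid I and join the two sides of I in γ, take a shortest one. Passing to a subpath or cutting out a loop does not increase the number of geodesics. So this path is embedded and meets γ only in its endpoints. With a subpath of γ it forms an embedded cycle having n ≥ 9 and k ≤ 4, contrary to Lemma 6. ∎

### 3.3 Proof of Proposition 3

*Contraction.* Let O = ⟨g⟩R₀. A geodesic of length at most d(v,O) + 2 starting at a vertex v contains at most m+3 vertices of γ, because d(v,γ) ≥ d(v,O) − m.

Let z and z′ lie in a ball with centre c that is disjoint from O, and let o and o′ be nearest points of O to them. Move c, z, z′ to nearest vertices. The observation above applies to each of the geodesics [z,o], [c,z], [c,z′], [z′,o′]. They form a path from o to o′ containing at most 4(m+3) vertices of γ. Lemma 7 now bounds d(o,o′) in terms of m.

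*WPD.* By the triangle inequality it suffices to use the base point R₀. Given an integer K, choose a multiple n of m with n > 2K + 9m + 1. Suppose h moves R₀ and Rₙ by at most K.

Apply Lemma 7 to the path consisting of [R₀,hR₀], the segment of hγ from hR₀ to hRₙ, and [hRₙ,Rₙ]. Its first and last parts avoid the window R_{K+1}, …, R_{K+9m}. Hence hR_j = Rᵢ for some i, j ∈ {0, …, n}. These cells are finite and G acts freely on X, so there are only finitely many such h.

Therefore G is virtually cyclic or acylindrically hyperbolic.

*The remaining assertions.* We make two observations.

First, the stabiliser of an edge of γ preserves a finite tree Rᵢ ∩ Rᵢ₊₁ ⊂ X, so it is trivial.

Second, if h normalises ⟨gᵏ⟩ for some k > 0, then hγ = γ. Indeed, hγ is at finite Hausdorff distance from γ. As in the WPD argument, Lemma 7 shows that hγ meets every window. Convexity gives hγ = γ.

An element of a finite normal subgroup commutes with some gᵏ, where k > 0. So it acts on γ as a translation of finite order, and is trivial by the first observation.

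If G is virtually cyclic, some ⟨gᵏ⟩ is normal, so G preserves γ. Since G is transitive on the vertices of X, every vertex of X then lies in exactly two of the Rᵢ, and these are consecutive. This defines an equivariant surjection from the vertices of X to the edges of γ. It is injective because edge stabilisers are trivial. Thus every Rᵢ has two vertices, and G acts simply transitively on the edges of a line. So G is ℤ or D_∞. ∎

## 4. Infinitely many components

**Proposition 8.** Every infinite family 𝓕 of wide components contains the components of a circuit.

### 4.1 Generic components

For a finite set A ⊂ S and a component R, let R^A be the subgraph consisting of all vertices of R and all edges labelled in A. Let d_A be its path metric, which may take the value ∞. Call R *(A,M)-generic* if the following paths in R are pieces:

- all reduced paths in R^A of length at most M;
- all reduced paths labelled tsᵏ, where s, t ∈ A^± and k ≥ 0.

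**For fixed A and M, all but finitely many components are generic.** Indeed, a word read in two different components is a piece. So each of the finitely many short words excludes at most one component. Each pair (t,s) also excludes at most one, since tsᵏ is a prefix of tsᵏ′ when k ≤ k′.

We need two more observations.

- **(O1)** Suppose that all paths labelled by powers of s in a finite component are pieces. Following s-edges from any vertex then leads to a vertex v with s ∉ out(v). Otherwise an essential closed path would be a piece.
- **(O2)** Let r ≠ R be a component with at most ℓ vertices and with labels in A. For x ∈ R and u ∈ r, every vertex of T(x|u) is at d_A-distance less than ℓ from x. This holds because a reduced piece in r is embedded.

The circuit will have two terms, (R,x,y) and (r,u,w), with R ≠ r. We must arrange

$$\delta\big(T(x|w),\,T(y|u)\big)\ge3,\qquad \delta\big(T(u|y),\,T(w|x)\big)\ge2. \tag{2}$$

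Fix distinct r₁, r₂, r₃ ∈ 𝓕, and let A be the set of letters occurring on them.

### 4.2 First case: R^A has a vertex of degree at most one for infinitely many R ∈ 𝓕

Let ℓ bound the numbers of vertices of r₁, r₂, r₃. Choose such an R that is different from these three and is (A,2ℓ)-generic. Let x have degree at most one in R^A.

By Lemma 1(c), R has vertices outside N(x). Choose one, y, maximising k = d_A(y,N(x)). We claim that either k ≥ ℓ, or y has degree at most one in R^A.

Suppose not. Let α be a shortest path in R^A from N(x) to y. Continue it without backtracking by an edge e of R^A, and return to N(x) by a shortest path β in R^A. By maximality, |β| ≤ k, so β does not begin with e⁻¹. Thus αeβ is reduced and has length at most 2k+1 < 2ℓ. It is a piece passing through y, contrary to Lemma 1(b). This proves the claim.

Choose a ∈ A^± with out(x) ∩ A^± ⊂ {a}. If y has degree at most one in R^A, choose b likewise for y. Otherwise put b = a.

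For each letter, at most one component contains a non-piece labelled by a power of that letter. So in some r ∈ {r₁,r₂,r₃}, all paths labelled by powers of a or of b are pieces. By (O1), there is w ∈ r with a ∉ out(w). Then T(x|w) = {x} and T(w|x) = {w}. Choose u₀ ∈ r with δ(u₀,w) ≥ 3.

- If k ≥ ℓ, put u = u₀. By (O2), T(y|u) misses N(x). Every vertex of T(u|y) is joined to u by a piece. So (2) holds.
- Otherwise, follow b-edges from u₀ to a vertex u with b ∉ out(u). The path followed is a piece, so δ(u,w) ≥ 2. Also T(y|u) = {y} and T(u|y) = {u}. Again (2) holds.

### 4.3 Second case: R^A has minimum degree at least two for all but finitely many R ∈ 𝓕

Discard the exceptions from 𝓕. Choose an (A,1)-generic r ∈ 𝓕, and fix a vertex u ∈ r. Let ℓ be the number of vertices of r, and let B consist of A and the letters on r. Put

K = (2|B|)^ℓ, n = 50ℓ²|B|K² + 1.

Choose a (B,2n)-generic R ∈ 𝓕 with R ≠ r. For v ∈ R, let U(v) be the set of vertices at d_B-distance less than ℓ from v. It has at most K elements. By (O2), it contains T(v|v′) for every v′ ∈ r.

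The next lemma reduces the second inequality in (2) to avoiding a single word.

**Lemma 9.** For every y ∈ R there are a vertex w ∈ r and a reduced word ω over B, with 1 ≤ |ω| ≤ ℓ, such that:

- ω is not a power of a letter of A^±;
- δ(T(u|y), T(w|x)) ≥ 2 for every x ∈ R from which ω cannot be read.

*Proof.* Put C = T(u|y). The graph r^A contains an embedded cycle. By Lemma 1(a), some edge e of this cycle is not in N(C). Let w be its terminal vertex.

If w ∉ N(C), the inequality holds for every x. Take ω to be the label of the cycle. It is not a power of a letter, by genericity.

Suppose w ∈ N(C). Every piece with an endpoint in N₁(C) lies in N(C). Since e is a piece, w ∉ N₁(C). Let π be the shortest path in the tree N(C) from w to the subtree N₁(C), and let ω be its label.

The reduced path eπ ends in N₁(C) but does not lie in N(C), so it is not a piece. By genericity, ω is not a power of a letter of A^±.

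Finally, suppose that T(w|x) meets N₁(C). Then some reduced path from w to N₁(C) has a label readable from x. This path is a piece, so it lies in the tree N(C) and begins with π. Hence ω can be read from x. ∎

We now distinguish two subcases.

**Subcase (i): R^B contains a reduced path of length 8ℓ all of whose vertices have degree two in R^B.**

Let z be its midpoint, and let I₁ and I₂ be its two halves. Choose y₀ ∈ R outside N(z), and a reduced path y₋ₙ, …, y₀, …, yₙ in R^B. By Lemma 1(b), N(z) misses one half of this path. Say it misses y₁, …, yₙ.

For 1 ≤ j ≤ n we then have z ∉ N(y_j). By Lemma 1(b) again, N(y_j) misses I₁ or I₂. So for one of these halves, say I, at least n/2 indices j satisfy δ(I,y_j) ≥ 3.

For a vertex v ∈ I, call j ∈ {1, …, n} *v-bad* if N(v) meets U(y_j) but does not contain y_j. There are at most 2ℓ such indices. To see this, let j₁ and j₂ be the least and greatest. Go from N(v) to y_{j₁} by a path in R^B of length less than ℓ, continue along y_{j₁}, …, y_{j₂}, and return to N(v) by another path in R^B of length less than ℓ. The reduction has length at most 2n, so it is a piece and lies in N(v). It contains y_j whenever j₁ + ℓ ≤ j ≤ j₂ − ℓ. None of these indices is v-bad, which gives the bound.

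Since n/2 > 2ℓ(4ℓ+1), some j with δ(I,y_j) ≥ 3 is not v-bad for any v ∈ I. For y = y_j we obtain

δ(I, U(y)) ≥ 3.

Take w and ω from Lemma 9, and let J be the middle subpath of I of length 2ℓ. We claim that ω cannot be read from some vertex x ∈ J.

Otherwise the first letter s of ω lies in out(v) for every v ∈ J. It belongs to A^±, because these vertices have degree two in R^B and degree at least two in R^A. Read ω from the midpoint of J. The path stays in J. At any vertex it enters by an s-edge, the two available letters are s⁻¹ and s. Since ω is reduced, it is a power of s, a contradiction.

For this x we have U(x) ⊂ I. Both inequalities in (2) follow.

**Subcase (ii): there is no such path.**

Write |·| for the number of vertices of a graph. We first show that every vertex z ∈ R satisfies

$$|N(z)|\le 25\ell\,|R|/n. \tag{3}$$

By Lemma 1(a) and (b), the vertices of N(z) induce a forest in R^B. Let F be a component of this forest. The number of edges of R^B leaving F is

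o(F) = 2 + Σ_{v∈F} (deg v − 2),

where degrees are taken in R^B. So F has at most o(F) vertices of degree at least three. Deleting them leaves at most 3o(F) paths, each with at most 8ℓ vertices. Hence |F| ≤ 25ℓ·o(F). Summing over F gives |N(z)| ≤ 25ℓo, where o is the number of edges of R^B leaving N(z).

Extend each of these o edges to a reduced path of length n in R^B. The resulting no non-initial vertices are pairwise distinct. Otherwise two distinct non-trivial initial subpaths p and p′ would have the same endpoint. The reduction of pp′⁻¹ would be a piece with endpoints in N(z), containing the first edge of p or of p′. This contradicts Lemma 1(b). Thus no ≤ |R|, which proves (3).

By (O1), for each s ∈ B^± there is a vertex x_s ∈ R with s ∉ out(x_s). The set P = ⋃_s U(x_s) has at most 2|B|K elements. By (3), the number of vertices y ∈ R with δ(P,U(y)) ≤ 2 is at most

2|B|K · K · 25ℓ|R|/n < |R|.

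Choose y with δ(P,U(y)) ≥ 3, and take w and ω from Lemma 9. Put x = x_s, where s is the first letter of ω. Then (2) holds.

This completes the proof of Proposition 8. ∎

### 4.4 Proof of Theorem A

Recall that a non-trivial free product other than D_∞ is acylindrically hyperbolic, through its action on the Bass–Serre tree, and has no non-trivial finite normal subgroup.

Assume hypothesis 1. If there are infinitely many wide components, apply Propositions 8 and 3. The groups ℤ and D_∞ are excluded because they are finitely presented. If there are only finitely many wide components, Lemma 2 gives G = G₀ ∗ F, with G₀ finitely presented and F free. Then F has infinite rank, and the conclusion holds.

Assume hypothesis 2. All but finitely many of the given components are (S,1)-generic, hence wide, and have more than two vertices. Apply Proposition 8 to these components, and then Proposition 3. ∎

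## 5. Proof of Theorem B

Now Γ is a disjoint union of cycles. By Proposition 3, we may assume that Γ has no circuit. By Proposition 8, it then has finitely many wide components. After finitely many applications of Lemma 2, we reach a finite graph all of whose components are wide. We again call it Γ, and may again assume that it has no circuit.

If some letter does not occur in Γ, then G has ℤ as a free factor, and we are done. If |S| ≤ 1, then G is cyclic. So assume that every letter occurs and |S| ≥ 2.

Call vertices x and y *opposite* if they lie in the same component and δ(x,y) ≥ 3. Every vertex has an opposite vertex, by Lemma 1(c). Call x and y *transverse* if out(x) ∩ out(y) = ∅. Transverse vertices are inequivalent and satisfy T(x|y) = {x}.

Let Z be the set of vertices that are transverse to some vertex. Call a vertex of Z *good* if it is opposite to a vertex of Z, and *bad* otherwise.

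A *walk* is a sequence x₁, y₁, x₂, y₂, … in Z in which yᵢ is opposite to xᵢ and transverse to xᵢ₊₁. A walk ending at a good vertex x_k can be prolonged to x_{k+1}. An infinite walk would repeat some xᵢ and give a circuit with all gaps at least 3. So there is no infinite walk.

**Step 1: the set Z.** We begin with a count.

> (∗) If out(v) = {s,t} with t ≠ s⁻¹, then v is transverse to a vertex of its own component.

Let n_s and n_t be the numbers of edges labelled s^{±1} and t^{±1} in that component. At most n_s + n_t − 1 of its vertices have s or t as an outgoing letter. This is less than its number of edges, which equals its number of vertices. This proves (∗).

If every vertex were in Z, every vertex would be good and there would be an infinite walk. So some vertex is not in Z. By (∗), its outgoing letters are a and a⁻¹ for some a ∈ S. It follows that every set out(v) meets {a,a⁻¹}, and that

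Z = { v : out(v) ≠ {a,a⁻¹} }.

This set is non-empty because |S| ≥ 2. Since there is no infinite walk, there is a bad vertex.

**Step 2: bad vertices.** Let x be bad, and let E be its component. Then Q = N(x) is an arc of the cycle E. The interior vertices of the complementary arc σ are the vertices opposite to x, and none of them is in Z. So, suitably oriented, σ is labelled aⁿ with n ≥ 2. Let p and q be its initial and terminal vertices. By Lemma 1(b), σ is not a piece.

The cycle E is not labelled by a power of a, because x ∈ Z. Hence the two endpoints of any a-edge of E are inequivalent. This has two consequences.

- The word aⁿ⁻¹ labels a piece, so σ is a concatenation of two pieces.
- The path σ does not extend to a path labelled aⁿ⁺¹, so p, q ∈ Z.

At most one component contains a non-piece labelled by a power of a. So every bad vertex lies in E.

Suppose there is another component E′. The word aⁿ cannot be read in E′, so E′ meets Z. All vertices of E′ ∩ Z are good, and (∗) gives an infinite walk inside E′. This is impossible. Thus Γ = E.

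If E has a non-trivial automorphism, the single relator is a proper power. Then G is hyperbolic by Newman's spelling theorem [LS, §IV.5]. It contains a non-abelian free group, by the Freiheitssatz if |S| ≥ 3 and by [St] if |S| = 2. So it is acylindrically hyperbolic, as required.

**Step 3: the case where E has no non-trivial automorphism.** We construct a circuit, which is a contradiction.

Now σ is the only non-piece labelled by a positive power of a. By Step 2, every bad vertex x′ therefore has N(x′) = Q. So x′ divides Q into two paths, each a concatenation of at most two pieces.

Let q⁺ be the neighbour of q in Q. It lies in Z, and the edge from q to q⁺ is a piece. If one of p, q, q⁺ were bad, Q would be a concatenation of at most three pieces, and E of at most five. Hence all three are good. Write

out(q) = {a⁻¹, t}, out(q⁺) = {t⁻¹, a^ε}, out(p) = {a, t′},

where t, t′ ∉ {a,a⁻¹} and ε = ±1. If ε = 1, then q and q⁺ are transverse. If t′ ≠ t, then p and q are transverse. Otherwise p and q⁺ are transverse.

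So there are two transverse good vertices, which we call y₀ and x₁. Choose x₀ ∈ Z opposite to y₀. Start a walk at x₁ and prolong it until it reaches a bad vertex x_k. Then k ≥ 2. Choose y_k opposite to x_k. Since y_k ∉ Z and x₀ ∈ Z, these two vertices are inequivalent.

In the cyclic sequence (E,xᵢ,yᵢ), 0 ≤ i ≤ k, the gaps at 1, …, k−1 are at least 3. The gaps at 0 and k are

δ(T(x₀|y_k), y₀) ≥ 3 − 1 and δ(x_k, T(y_k|x₀)) ≥ 3 − 1.

So this sequence is a circuit. ∎

## 6. Proof of Theorem C

The example uses a difference set, in the spirit of Essert's panel-regular lattices [Es].

Let Γ have vertices (i,k), where i ∈ {1,2,3} and k ∈ ℤ/7. Call i the *type* of the vertex. The edges are those of the following fourteen arcs, each labelled ab:

P_k : (1,k) → (2,k) → (3,k),

L_k : (3,k) → (1,k+1) → (2,k+3).

Each vertex lies in exactly one P_j and one L_k. The arcs P_j and L_k meet exactly when j − k ∈ {0,1,3}, and then they meet in one vertex. So the intersection graph H of the arcs is the incidence graph of the Fano plane. It is connected and has girth six.

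The sets of outgoing letters at types 1, 2 and 3 are

{a, a⁻¹, b}, {a⁻¹, b, b⁻¹}, {a, b⁻¹}.

Thus the labelling is reduced. Since ℤ/7 acts by translation, the equivalence classes of vertices are exactly the types.

The letter a is read from types 1 and 3, and leads to types 2 and 1 respectively. The letter b is read from types 2 and 1, and leads to types 3 and 2 respectively. It follows that the reduced pieces are exactly the subpaths of the fourteen arcs and of their inverses. It also follows that, as v′ ranges over the two types different from that of v, the sets T(v|v′) are the vertex sets of the two arcs through v.

Any five arcs span a forest in H, so their union is a forest in Γ. Hence Γ is Gr(6)-labelled.

Consider the nerve W of Section 3. Each vertex of X lies in exactly three cells, one for each type. By the description of the sets T(v|v′), the cells adjacent to a cell R correspond bijectively, by intersection, to the fourteen arcs of R. By Lemma 4, two of these cells are adjacent exactly when their arcs meet. So every vertex link of W is H.

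By Lemma 5, W is a simply connected triangle complex whose links are incidence graphs of projective planes. It is therefore a Euclidean building of type Ã₂ [Ti]. It is locally finite, and G acts transitively on its vertices with finite stabilisers. So G is quasi-isometric to W.

Any two points of W lie in a flat plane, and this property passes to asymptotic cones. Hence G is not virtually cyclic, and its asymptotic cones have no cut points. All asymptotic cones of a finitely generated acylindrically hyperbolic group have cut points [Si]. So G is not acylindrically hyperbolic. ∎
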